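\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\D{{\cal D}}
\def\LL{{\cal L}}
\def\BB{{\cal B}}
\def\rk{{\rm rk}}
\def\Tor{{\rm Tor}}
\def\Ker{{\rm Ker}\,}
\def\skipaline{\vskip 12pt plus 1pt}
\def\sect#1{\skipaline\skipaline\centerline{\bf #1}\nobreak}
\def\pt#1{\skipaline\noindent{\bf #1}\ }
\def\pf{\skipaline{\sl Proof.}\ }

\title{Factorization of the noncommutative Alexander polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract} The Thurston norm of a primitive cohomology class of a
3-manifold is the degree of its Alexander polynomial over the Linnell skew
field. We determine how this polynomial factors. For a hyperbolic manifold it
is irreducible. In general, its non-cyclotomic factors correspond bijectively
to the hyperbolic pieces of the torus decomposition on which the class is
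non-zero. We also obtain a homological characterization of pseudo-Anosov maps.

{\bf AMS Classification} 57K31, 57K14, 57K20, 16K40

{\bf Keywords} 3-manifolds, skew fields, Alexander polynomial, Thurston norm,
torus decomposition, pseudo-Anosov maps

\sect{Introduction}

\skipaline We show that the noncommutative Alexander module of a 3-manifold
records the torus decomposition of the manifold. For knots this gives a
converse to Seifert's formula for the Alexander polynomial of a satellite:
apart from cyclotomic factors, the noncommutative polynomial factors only when
an incompressible torus forces it to.

Call a 3-manifold $M$ {\it admissible} if it is compact, connected, orientable
and irreducible, its boundary is empty or consists of tori, and it is not a
solid torus. Set $\pi=\pi_1(M)$. Let $\psi\in H^1(M;\Z)$ be primitive, i.e., an
epimorphism $\pi\to\Z$, and let $\|\psi\|_T$ be its Thurston norm [Th1].
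Extending results of McMullen [McM], Cochran [Co] and Harvey [Ha], Turaev [Tu]
estimated $\|\psi\|_T$ from below by the rank of a twisted homology module. His
coefficients form a skew Laurent polynomial ring over an arbitrary skew field.

The question of sharpness has since been settled. Friedl and Vidussi [FV] did
this for twisted Alexander polynomials. Friedl and L\"uck [FL1] did it for the
following canonical coefficients. Let $\D(\pi)$ be the Linnell skew field of
$\pi$ (see Sect. 1.1) and set $K=\D(\Ker\psi)$. The subring
$\Lambda\subset\D(\pi)$ generated by $K$ and $\pi$ is a skew Laurent polynomial
ring $K[t^{\pm1}]$, where $t\in\pi$ and $\psi(t)=1$. By [FL1, Theorem 0.2],
$$\rk_K H_1(M;\Lambda)=\|\psi\|_T.\eqno(0.1)$$
This equality is at the basis of the recent solution of Simon's genus problem
[SP] and of the theory of Thurston norms for groups [JKS].

These works use the rank of $H_1(M;\Lambda)$. We study the module itself. (All
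our modules are left modules.) Since $\Lambda$ is a principal ideal domain,
$H_1(M;\Lambda)$ is a finite sum of modules $\Lambda/\Lambda p_i$. The product
of the $p_i$ is the {\it noncommutative Alexander polynomial} of $(M,\psi)$. Its
irreducible factors, up to similarity, are the composition factors of
$H_1(M;\Lambda)$, and their degrees are the $K$-ranks of these factors.

\pt{Theorem 1.} {\sl Let $M$ be an admissible 3-manifold whose interior has a
complete hyperbolic metric of finite volume. For every primitive
$\psi\in H^1(M;\Z)$, the $\Lambda$-module $H_1(M;\Lambda)$ is simple. In other
words, the noncommutative Alexander polynomial is irreducible.}

\skipaline The class $\psi$ need not be fibered, and $M$ may be closed. Nothing
of this kind holds for the classical polynomial: every Seifert matrix is
realized by a hyperbolic knot [Fr2].

By the {\it pieces} of $M$ we mean the components of the complement of an open
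regular neighborhood of the JSJ tori. Each piece is hyperbolic or Seifert
fibered. Call a simple $\Lambda$-module {\it cyclotomic} if it is a composition
factor of $\Lambda/\Lambda(1-g)$ for some $g\in\pi$ with $\psi(g)\neq0$.

\pt{Theorem 2.} {\sl Let $M$ be an admissible 3-manifold and let
$\psi\in H^1(M;\Z)$ be primitive. Let $N_1,\dots,N_r$ be the hyperbolic pieces
of $M$ on which $\psi$ is non-zero. Then
$$H_1(M;\Lambda)=H_1(N_1;\Lambda)\oplus\dots\oplus H_1(N_r;\Lambda)\oplus C,$$
where all composition factors of $C$ are cyclotomic. The modules
$H_1(N_i;\Lambda)$ are simple, non-cyclotomic and pairwise non-isomorphic, and
$\rk_K H_1(N_i;\Lambda)=\|\psi|_{N_i}\|_T$.}

\skipaline Thus the module determines the number $r$ and the contribution of
each of these pieces to the Thurston norm. Both theorems will be deduced from a
statement about surfaces.

\pt{Theorem 3.} {\sl Let $f$ be an orientation-preserving homeomorphism of a
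compact connected oriented surface $S$. Let $Y\subset S$ be an essential
connected subsurface such that $f(Y)=Y$ and $f|_Y$ is isotopic to a
pseudo-Anosov map. Let $Z$ be the closure of $S\setminus Y$ and set
$D=\D(\pi_1(S))$. Then every $f$-invariant $D$-subspace of
$$H_1(S;D)=H_1(Y;D)\oplus H_1(Z;D)$$
either contains $H_1(Y;D)$ or is contained in $H_1(Z;D)$. In particular, for a
pseudo-Anosov $f$ the only invariant subspaces are $0$ and $H_1(S;D)$.}

\skipaline Here $f$ acts semilinearly, through an automorphism of $\pi_1(S)$
which it induces. The choice of this automorphism does not affect the set of
invariant subspaces.

The homological criterion of Casson and Bleiler [CB, Lemma 5.1] is a sufficient
condition for $f$ to be pseudo-Anosov, based on the irreducibility of the
characteristic polynomial; see [KM] for its final form. It is far from
necessary. Finite covers do not repair this, since a lift always preserves a
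proper subspace of homology, cf. [Ko], [MS]. Over $D$ we obtain a condition
which is necessary and sufficient (Sect. 6.3).

Theorem 3 is a linear analogue of the fact that a finitely generated subgroup
invariant under a pseudo-Anosov map is peripheral or of finite index, cf. [SS],
[BFH]. To prove it, we attach to an invariant subspace a canonical finitely
presented module over $\Q[\pi_1(S)]$ and try to cut this module along the leaves
of the attracting lamination. The construction of the module is modelled on
Cohn's theory of bound modules [Coh] and on Jaikin-Zapirain's use of submodules
with extremal $L^2$-Betti numbers [Ja]. The device of pushing generators to
infinity comes from the theory of $\Sigma$-invariants, cf. [BG]; it is made
available here by a theorem of Kielak [Ki].

Sections 1--3 contain the lemmas needed for Theorem 3, which is proven in
Sect. 4. Theorems 1 and 2 are proven in Sect. 5. Section 6 treats special cases
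and indicates the limits of the results.

\sect{1. Skew fields and surface groups}

\pt{1.1. Linnell skew fields.} Every group $\Gamma$ considered below is a
subgroup of the fundamental group of an admissible 3-manifold with $b_1>0$, and
is therefore locally indicable. The division closure $\D(\Gamma)$ of
$\Q[\Gamma]$ in the algebra of operators affiliated with $\Gamma$ is then a skew
field [Li], [JL]. Automorphisms of $\Gamma$ extend to $\D(\Gamma)$, and
$\Gamma'\subset\Gamma$ implies $\D(\Gamma')\subset\D(\Gamma)$. We use the
following standard facts, see [Li] and [Lu, Chapter 10].

\smallskip
(A) If $\Gamma'$ has finite index in $\Gamma$, then
$\D(\Gamma)=\oplus_g\D(\Gamma')g$, where $g$ runs over coset representatives.
If $\Gamma'$ is normal and $\Gamma/\Gamma'\cong\Z^n$, then $\D(\Gamma')$ and
$\Gamma$ generate a crossed product $\D(\Gamma')*\Z^n$. This is a Noetherian
domain with field of quotients $\D(\Gamma)$.

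\smallskip
For a space $X$ mapping to $B\Gamma$ and a ring $R\supset\Q[\Gamma]$, we write
$H_*(X;R)$ for the homology of $R\otimes_{\Q[\Gamma]}C_*(\tilde X)$, where
$\tilde X$ is the induced $\Gamma$-covering of $X$. If a circle represents
$g\in\Gamma$ and $1-g$ is invertible in $R$, then this circle is $R$-acyclic.
So is any torus having it as a factor. The Mayer-Vietoris sequence now gives the
splitting in Theorem 3.

\pt{1.2. Modules over a surface group.} Until the end of Sect. 4 we keep the
notation of Theorem 3. Set $\Pi=\pi_1(S)$, and let $G=\Pi\rtimes\Z$ be the
fundamental group of the mapping torus of $f$. Unless stated otherwise, modules,
tensor products and $\Tor$ are taken over $\Q[\Pi]$.

The group $\Pi$ is an extension of $\Z$ by a free group. Therefore the following
holds, see [HL, Sect. 3] or [SP, Sect. 3.1].

\smallskip
(B) We have $D\otimes D=D$ and $\Tor_1(D,D)=0$. For every module $X$ we have
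$\Tor_2(D,X)=0$. Every finitely generated submodule of $D^m$ is finitely
presented.

\smallskip
In particular, the ring $\Q[\Pi]$ is coherent. Also, an inclusion of modules
$X'\subset X$ induces an inclusion $\Tor_1(D,X')\subset\Tor_1(D,X)$. We shall
also use that over the rational group ring of a free group, all submodules of
free modules are free [Coh].

\pt{1.3. Lemma.} {\sl Let $B$ be a finitely presented module with
$D\otimes B=0$. Then there are a subgroup $\Pi'\subset\Pi$ of finite index, a
homomorphism $\alpha:\Pi'\to\Z$, and a finite dimensional $\Q$-subspace
$U\subset B$ generating $B$ over $\Q[\Pi']$, with the following properties.

{\rm(i)} Some $\tau\in G\setminus\Pi$ normalizes $\Pi'$ and satisfies
$\alpha(\tau g\tau^{-1})=\alpha(g)$ for all $g\in\Pi'$.

{\rm(ii)} There are finite sets $\Theta_+,\Theta_-\subset\Pi'$ such that
$\alpha\geq1$ on $\Theta_+$, $\alpha\leq-1$ on $\Theta_-$, and
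$U\subset\sum_{\theta\in\Theta_\pm}\theta U$ for each of the two signs.}

\pf The mapping torus of $f$ has a hyperbolic piece [Th2]. Hence $G$ is
virtually special [Ag2], [Wi], [PW] and contains an RFRS subgroup $G_0$ of
finite index [Ag1].

For a group $H$ and $\beta\in H^1(H;\R)$, let $\widehat{\Q H}^\beta$ be the
Novikov ring. It consists of the series over $H$ having only finitely many terms
below any level of $\beta$. Kielak's theorem [Ki, Theorem 5.2], taken in degree
$0$, says the following. Let $X$ be a finitely presented $\Q[G_0]$-module with
$\D(G_0)\otimes_{\Q[G_0]}X=0$. Then there are a subgroup $H\subset G_0$ of finite
index and a non-empty open subset of $H^1(H;\R)$, symmetric about $0$, such that
$\widehat{\Q H}^\beta\otimes_{\Q[H]}X=0$ for all $\beta$ in this subset.

By (A), this applies to the module $X$ induced to $G_0$ from the restriction of
$B$ to $\Pi\cap G_0$. Set $\Pi'=\Pi\cap H$. As a $\Q[H]$-module, $X$ has the
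direct summand $\Q[H]\otimes_{\Q[\Pi']}B$. After rescaling a rational class, we
obtain an integral $\beta$ with
$\widehat{\Q H}^{\pm\beta}\otimes_{\Q[\Pi']}B=0$. Set $\alpha=\beta|_{\Pi'}$.
Any $\tau\in H\setminus\Pi$ satisfies (i).

Present $B$ over $\Q[\Pi']$ by a column $u$ of generators and a matrix $\Xi$ of
relations, so that $\Xi u=0$. Let $U$ be the $\Q$-span of the generators. The
matrix $\Xi$ has a left inverse over $\widehat{\Q H}^\beta$. Truncating it, we
get matrices $T,T'$ over $\Q[H]$ with $T\Xi=1-T'$, where $\beta\geq1$ on the
support of $T'$. Delete from $T$ and $T'$ all terms outside $\Pi'$. The equality
persists because $\Xi$ is a matrix over $\Q[\Pi']$. Hence $u=T'u$, which gives
$\Theta_+$. The class $-\beta$ gives $\Theta_-$.

\sect{2. The model of a subspace}

\pt{2.1. The module $\BB$.} Let $I$ be the augmentation ideal of $\Q[\Pi]$. Set
$\hat V=D\otimes I$ and $\delta(g)=1\otimes(g-1)\in\hat V$ for $g\in\Pi$. Then
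$\delta(gh)=\delta(g)+g\delta(h)$. The $D$-linear map $\partial:\hat V\to D$ with
$\partial\delta(g)=g-1$ is onto, and its kernel is
$V=\Tor_1(D,\Q)=H_1(S;D)$.

Fix a $D$-subspace $W\subset V$ and set $E=V/W$. Consider the $\Q$-vector space
$$\BB=\{x\in\hat V/W\mid\partial x\in\Q\}.$$
The formula
$$g\cdot x=gx-(\partial x)\,\delta(g)\eqno(2.1)$$
defines a linear action of $\Pi$ on $\BB$ which preserves $\partial$. On $E$ it
is the usual action. We obtain an exact sequence of modules
$$0\to E\to\BB\stackrel{\partial}{\to}\Q\to0.\eqno(2.2)$$
By (B), every finitely generated submodule of $\BB$ is finitely presented. Hence
the intersection of two such submodules is finitely generated.

Pick $p\in\BB$ with $\partial p=1$. The homomorphism $\Q[\Pi]\to\BB$ sending $1$
to $p$ maps $I$ into $E$. It induces the map $v\mapsto(\partial v)p-v$ from
$\hat V$ to $D\otimes E=E$. Therefore the connecting homomorphism
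$\Tor_1(D,\Q)\to D\otimes E$ of (2.2) is, up to sign, the projection $V\to V/W$.
Since $\Tor_1(D,E)=0$, the map $\partial$ identifies $\Tor_1(D,\BB)$ with $W$.

A {\it model} of $W$ is a finitely generated submodule $B\subset\BB$ such that
$$\Tor_1(D,B)=W\quad{\rm and}\quad D\otimes B=0.$$

\pt{2.2. Lemma.} {\sl Models exist, and the intersection of two models is a
model.}

\pf Since $\Tor$ commutes with direct limits, some finitely generated
$B'\subset\BB$ has $\Tor_1(D,B')=W$. Let $B$ and $X$ be the kernel and the image
of the map $B'\to D\otimes B'$. By (B), $X$ is finitely presented and
$\Tor_1(D,X)=0$. So $B$ is finitely generated, $\Tor_1(D,B)=W$, and the sequence
$0\to D\otimes B\to D\otimes B'\to D\otimes X$ is exact. Its last arrow has a
left inverse induced by the inclusion $X\subset D\otimes B'$. Thus
$D\otimes B=0$.

If $B_1,B_2$ are models, then $\Tor_1(D,B_1+B_2)=W$. The sequence
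$0\to B_1\cap B_2\to B_1\oplus B_2\to B_1+B_2\to0$ yields an exact sequence
$$0\to\Tor_1(D,B_1\cap B_2)\to W\oplus W\to W\to D\otimes(B_1\cap B_2)\to0,$$
in which the middle arrow is the difference map. Hence $B_1\cap B_2$ is a model.

\pt{2.3. Lemma.} {\sl There is a model contained in all other models.}

\pf By Lemma 2.2, it suffices to bound the length of a strictly decreasing chain
of models inside a given model $B_0\neq0$. Apply Lemma 1.3 to $B_0$. Since
$U\neq0$, property (ii) implies that $\alpha\neq0$. The group $P=\Ker\alpha$ has
infinite index in $\Pi$ and is therefore free.

Let $m$ be the maximum of $|\alpha|$ on $\Theta_+\cup\Theta_-$. Using $\Theta_+$
when $\alpha(g)<0$ and $\Theta_-$ when $\alpha(g)>m$, we see that $B_0$ is
spanned by the spaces $gU$ with $0\leq\alpha(g)\leq m$. So $B_0$ is generated
over $\Q[P]$ by a finite number $b$ of elements.

Let $B\subset B_0$ be a model and set $X=B_0/B$. We claim that $X$ is a free
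$\Q[P]$-module. The lemma follows from this claim. Indeed, the rank of $X$ is at
most $b$, and it increases strictly when $B$ decreases strictly.

The module $X$ is finitely presented over $\Q[\Pi]$ and $\Tor_1(D,X)=0$. Set
$R=\D(P)*(\Pi'/P)$. By Shapiro's lemma,
$$\Tor_1^{\Q[P]}(\D(P),X)=\Tor_1^{\Q[\Pi']}(R,X).$$
The right hand side is finitely generated over $R$, because $\Q[\Pi']$ is
coherent and $R$ is Noetherian. It is a torsion module, because by (A) its
localization is $\Tor_1(D,X)=0$. Hence it has finite dimension over $\D(P)$. The
kernel of an epimorphism $\Q[P]^b\to X$ is free, and we conclude that its rank is
finite. Thus $X$ is finitely presented over $\Q[P]$. Consequently
$X=\Q[P]\otimes_{\Q[P_0]}X_0$ for a finitely generated subgroup $P_0\subset P$
and a $\Q[P_0]$-submodule $X_0\subset X$.

For any $s\in\Pi'$, multiplication by $s$ shows that $X$ is also induced from
$P_1=sP_0s^{-1}$. Give $S$ a hyperbolic metric with geodesic boundary. In the
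covering of $S$ corresponding to $P$, the closed geodesics representing elements
of $P_0$ lie in a compact set. If $|\alpha(s)|$ is large, then the deck
transformation $s$ moves this set off itself. For such $s$ we have
$P_0\cap gP_1g^{-1}=1$ for all $g\in P$. By Mackey's formula, $X$ is free over
$\Q[P_0]$. Then its submodule $X_0$ is free over $\Q[P_0]$, and so $X$ is free
over $\Q[P]$.

\pt{2.4. Invariance.} Let $\varphi$ be an automorphism of $\Pi$ induced by $f$.
It acts on $D$ and on $\hat V$. If $W$ is invariant, then $\varphi$ induces a
$\Q$-linear automorphism $\Phi$ of $\BB$ with
$\Phi(g\cdot x)=\varphi(g)\cdot\Phi(x)$. This automorphism permutes the models.
Therefore it preserves the least one.

\sect{3. Modules and the circle at infinity}

\pt{3.1. Elements supported at infinity.} Fix a hyperbolic metric on $S$ with
geodesic boundary. The universal covering $\tilde S$ is a convex subset of the
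hyperbolic plane. Pick $o\in\tilde S$. Identifying $g\in\Pi$ with $go$, we
compactify $\Pi$ by its limit set $L$. A {\it line} is a geodesic with both
endpoints in $L$. The two {\it sides} of a line are the intersections of $L$
with the two open arcs bounded by its endpoints. The automorphism $\varphi$
extends to a homeomorphism of $\Pi\cup L$. In this way it acts on lines, and it
takes sides to sides.

Let $B$ be a finitely presented module and let $U\subset B$ be a finite
dimensional generating subspace. For $A\subset\Pi$, set $B_A=\sum_{g\in A}gU$.
For a compact set $J\subset L$, set
$$B(J)=\bigcap_O B_{O\cap\Pi},$$
where $O$ runs over the neighborhoods of $J$ in $\Pi\cup L$. The space $B(J)$
does not depend on $U$. Indeed, a change of $U$ enlarges the sets $O\cap\Pi$ by
a bounded amount, which is compensated by shrinking $O$. For an open set
$\Omega\subset L$, let $B(\Omega)$ be the union of the spaces $B(J)$ over all
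compact $J\subset\Omega$. This union is directed, so $B(\Omega)$ is a subspace.

For a line $\ell$ with sides $\Omega,\Omega'$, define the {\it crossing space}
$$X(\ell)=B(\Omega)\cap B(\Omega').$$
Clearly $X(g\ell)=gX(\ell)$ for $g\in\Pi$. If $B$ has an automorphism $\Phi$ as
in Sect. 2.4, then independence of $U$ gives $X(\varphi\ell)=\Phi X(\ell)$.

An element of $X(\ell)$ lies in $B(J)\cap B(J')$ for some compact $J\subset\Omega$
and $J'\subset\Omega'$. All lines close to $\ell$ also separate $J$ from $J'$.
Hence:

\smallskip
(C) Each element of $X(\ell)$ belongs to $X(\ell')$ for all lines $\ell'$
sufficiently close to $\ell$.

\pt{3.2. Lemma.} {\sl If $\ell$ is the axis of $c\in\Pi\setminus\{1\}$, then
$X(\ell)$ is a finitely generated $\Q[c^{\pm1}]$-module.}

\pf Split $\Pi=A\sqcup A'$ according to the position of $go$ with respect to
$\ell$. Then $X(\ell)\subset B_A\cap B_{A'}$. Let $x\in B_A\cap B_{A'}$. Lift $x$
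to elements $\xi,\xi'$ of $\Q[\Pi]\otimes_\Q U$ supported in $A$ and $A'$,
respectively. Since $B$ is finitely presented, $\xi-\xi'$ is a sum of relations
$\rho_j$ whose supports have diameter at most a constant $d$ depending only on
$B$ and $U$. The element $\xi$ is the sum of the parts of the $\rho_j$ supported
in $A$. If the support of $\rho_j$ does not meet both $A$ and $A'$, then this
part vanishes in $B$. Therefore $x\in B_{A''}$, where $A''$ consists of those $g$
for which $go$ is within distance $d$ of $\ell$. The set $A''$ is a finite union
of cosets $\langle c\rangle g$. It remains to note that $\Q[c^{\pm1}]$ is
Noetherian.

\pt{3.3. The lamination.} Let $\LL\subset S$ be the attracting geodesic
lamination of $f|_Y$ and let $\tilde\LL\subset\tilde S$ be its preimage. A
{\it leaf} means a leaf of $\tilde\LL$. We recall the required parts of the
Nielsen-Thurston theory, see [CB], [FLP].

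\smallskip
(L1) The lamination $\LL$ is minimal and has no isolated leaves. If $\gamma$ is
an essential non-peripheral simple closed curve in $Y$, then every leaf is a
limit, as $n\to\infty$, of lifts of the geodesics homotopic to $f^n(\gamma)$.

(L2) Let $\tilde Y$ be the convex hull of the limit set of $\pi_1(Y)$. The
leaves bounding a component of $\tilde Y\setminus\tilde\LL$ form a cycle or a
chain in which consecutive leaves are asymptotic. The fundamental group of a
component of $S\setminus\LL$ is trivial, cyclic, or conjugate to the fundamental
group of a component of $Z$.

(L3) The repelling lamination $\LL'$ is transverse to $\LL$ and carries a
transverse measure $\mu$. On segments of leaves, $\mu$ is comparable to length up
to multiplicative and additive constants. Acting on lines, $\varphi$ preserves
$\tilde\LL$ and $\tilde\LL'$, and so acts on $\tilde\LL\cap\tilde\LL'$. It
multiplies the $\mu$-measure of the leaf segment between two points of this set
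by a constant $\lambda>1$.

\pt{3.4. Lemma.} {\sl Let $B$ be a finitely presented module with
$D\otimes B=0$, and let $x\in B$.

{\rm(i)} For every leaf with sides $\Omega,\Omega'$ we have
$x\in B(\Omega)+B(\Omega')$.

{\rm(ii)} For every leaf sufficiently far from $o$ we have $x\in B(\Omega)$,
where $\Omega$ is the side bordering the half-plane which contains $o$.}

\pf Take $\Pi',\alpha,\tau,U,\Theta_\pm$ from Lemma 1.3. Choose a continuous
function $a:\tilde S\to\R$ with $a(gy)=a(y)+\alpha(g)$ for all $g\in\Pi'$ and
$y\in\tilde S$. It is coarsely Lipschitz. Below, $c$ and $C$ denote positive
constants.

We first show that for points $y,z$ on the same leaf,
$$|a(y)-a(z)|\leq C\log(2+d(y,z)).\eqno(3.1)$$
We may assume that $y,z\in\tilde\LL\cap\tilde\LL'$, since such points are coarsely
dense on every leaf. Conjugation by $\tau$ is a non-zero power of $\varphi$
composed with an inner automorphism. It induces a homeomorphism $F$ of
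$\tilde\LL\cap\tilde\LL'$. Replacing $\tau$ by $\tau^{-1}$ if necessary, we may
assume that $F$ contracts the $\mu$-measure of leaf segments by a fixed factor.
By Lemma 1.3(i), the continuous function $a\circ F-a$ is $\Pi'$-invariant. Hence
it is bounded. By (L3), after $O(\log(2+d(y,z)))$ applications of $F$ the two
points are at bounded distance. This proves (3.1).

For $g\in\Pi'$, an {\it ascending path} from $g$ is a sequence
$g_j=g\theta_1\cdots\theta_j$, $j\geq0$, with all $\theta_i\in\Theta_+$. Its
steps are bounded and each step increases $\alpha$ by at least $1$. So the
ascending paths are uniform quasi-geodesics. Their endpoints form a compact set
$J(g)\subset L$. By Lemma 1.3(ii), for each $j$ the space $gU$ lies in the sum of
the spaces $g_jU$ over all ascending paths from $g$. The points $g_j$ approach
$J(g)$ uniformly, so that
$$gU\subset B(J(g)).\eqno(3.2)$$
The geodesic ray from $o$ to a point of $J(g)$ stays at bounded distance from an
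ascending path. Therefore at all points $y$ of all such rays,
$$a(y)\geq c\,d(o,y)-C,\eqno(3.3)$$
where $C$ depends on $g$.

It suffices to prove the lemma for $x\in gU$ with $g\in\Pi'$.

(i) By (3.1) and (3.3), the endpoints of the leaf do not belong to $J(g)$. So
$J(g)$ is the disjoint union of the compact sets $J(g)\cap\Omega$ and
$J(g)\cap\Omega'$. The sets $J(g_j)$ lie in $J(g)$, and their diameters tend to
$0$ uniformly. For large $j$, each of them therefore lies in $\Omega$ or in
$\Omega'$. Now apply (3.2) to the spaces $g_jU$.

(ii) Let $q$ be the point of the leaf nearest to $o$. Suppose that $a(q)\leq0$.
A ray from $o$ to a point of $L\setminus\Omega$ passes within a universal
distance of $q$. When $d(o,q)$ is large, (3.3) shows that such a ray cannot end
in $J(g)$. Thus $J(g)\subset\Omega$, and $x\in B(\Omega)$ by (3.2). If
$a(q)>0$, we argue in the same way with $-a$ and $\Theta_-$.

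\sect{4. Proof of Theorem 3}

\pt{4.1.} Let $W\subset V$ be an invariant subspace and let $B\subset\BB$ be its
least model. By Sect. 2.4, $B$ is preserved by $\Phi$. We form the crossing
spaces in $B$, and we claim that
$$X(\ell)\cap E=0\quad\hbox{for every leaf }\ell.\eqno(4.1)$$

Pick $\gamma$ as in (L1). A lift of the geodesic homotopic to $\gamma$ has
infinite cyclic stabilizer. By Lemma 3.2, its crossing space has finite rank $k$
over the group ring of this stabilizer. Applying $\Phi^n$ and elements of $\Pi$,
we see that the rank is the same number $k$ for every lift of the geodesic
$\gamma_n$ homotopic to $f^n(\gamma)$.

Suppose that $0\neq x\in X(\ell)\cap E$. By (C), there is an open set of lines,
containing $\ell$, whose crossing spaces all contain $x$. By (L1), this set
contains $k+1$ distinct leaves. For large $n$ it therefore contains $k+1$
distinct lifts of $\gamma_n$. Write them as $g_0^{-1}m,\dots,g_k^{-1}m$, where
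$m$ is one lift, with stabilizer $\langle c\rangle$. The cosets
$\langle c\rangle g_i$ are distinct, and $g_ix\in X(m)$ for all $i$.

Since $X(m)$ has rank $k$, there are polynomials $p_i\in\Q[c^{\pm1}]$, not all
zero, with $\sum_ip_ig_ix=0$. The element $\sum_ip_ig_i$ of $\Q[\Pi]$ is non-zero
and so is invertible in $D$. But $x$ is a non-zero vector in the $D$-space $E$.
This contradiction proves (4.1).

\pt{4.2.} Suppose that $X(\ell)\neq0$ for some leaf $\ell$. We shall prove that
$H_1(Y;D)\subset W$.

The set of leaves with non-zero crossing space is $\Pi$-invariant, and it is open
by (C). By minimality it contains all leaves. By (4.1), each $X(\ell)$ contains a
unique element $p(\ell)$ with $\partial p(\ell)=1$. The function $p$ is
$\Pi$-equivariant, and it is locally constant by (C).

There is $\varepsilon>0$ such that $p$ takes equal values on leaves at distance
less than $\varepsilon$. Otherwise we would have pairs of leaves with different
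values and with distances tending to $0$. After translating them and passing to a
subsequence, both members would converge to the same leaf, contrary to local
constancy.

In particular, $p$ takes equal values on asymptotic leaves. By (L2), it takes a
single value on the leaves bounding any component of $\tilde Y\setminus\tilde\LL$.
Assigning this value to the points of the component, we extend $p$ to a locally
constant function on $\tilde Y$. Since $\tilde Y$ is connected, this function is
constant. Its value $p\in\BB$ is fixed by $\pi_1(Y)$.

By (2.1), this means that $\delta(g)=(g-1)p$ in $\hat V/W$ for all
$g\in\pi_1(Y)$. Any element of $H_1(Y;D)$ has the form $v=\sum_id_i\delta(g_i)$
with $g_i\in\pi_1(Y)$, $d_i\in D$ and $\sum_id_i(g_i-1)=0$. Its image in
$\hat V/W$ is $\sum_id_i(g_i-1)p=0$. Thus $v\in W$.

\pt{4.3.} Suppose now that $X(\ell)=0$ for all leaves $\ell$. We shall prove that
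$W\subset H_1(Z;D)$.

By Lemma 3.4(i), $B=B(\Omega)\oplus B(\Omega')$ for the two sides of any leaf.
Let $e_\Omega$ and $e_{\Omega'}=1-e_\Omega$ be the corresponding $\Q$-linear
projections. Two leaves do not cross. So their sides can be labelled in such a
way that $\Omega_1\subset\Omega_2$ and $\Omega_2'\subset\Omega_1'$. Comparing
images and kernels, we obtain
$$e_{\Omega_1}e_{\Omega_2}=e_{\Omega_2}e_{\Omega_1}=e_{\Omega_1}.$$
Hence the linear span ${\cal A}$ of all the $e_\Omega$ is a commutative algebra
with unit.

For each $x\in B$, the set of vectors $e_\Omega x$ is finite. Indeed, for leaves
far from $o$ these vectors are $x$ and $0$, by Lemma 3.4(ii). The remaining
leaves form a compact set. On this set the decomposition of $x$ is locally
constant, because its two summands lie in spaces $B(J)$, $B(J')$ with $J,J'$
compact subsets of the two sides.

Thus ${\cal A}$ is spanned by commuting idempotents and acts locally finitely. It
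follows that $B=\oplus_\chi B_\chi$, where $\chi$ runs over the characters of
${\cal A}$ with non-zero eigenspace $B_\chi$. The group $\Pi$ permutes these
summands. Let $\Pi_\chi$ be the stabilizer of $\chi$.

The axis of an element $g\in\Pi_\chi\setminus\{1\}$ cannot cross a leaf. If it
did, one side $\Omega$ of this leaf would have $\chi(e_\Omega)=1$. Replacing $g$
by $g^{-1}$ if necessary, we may assume that $\Omega$ contains the attracting
fixed point of $g$. For $0\neq x\in B_\chi$ we then have $e_{g^n\Omega}x=x$ for
all $n$. On the other hand, Lemma 3.4(ii) gives $e_{g^n\Omega}x=0$ for large $n$.

Assume that $\Pi_\chi$ is neither trivial nor cyclic. The pairs of endpoints of
its axes are dense among all pairs of its limit points. So no leaf meets the
interior of the convex hull of its limit set. This interior is non-empty and
therefore lies in a unique component of $\tilde S\setminus\tilde\LL$, which is
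preserved by $\Pi_\chi$. By (L2), $\Pi_\chi$ is conjugate into the fundamental
group of a component of $Z$.

The module $B$ is the direct sum, over the orbits of characters, of the modules
induced from the $\Q[\Pi_\chi]$-modules $B_\chi$. By Shapiro's lemma, the image
of $\Tor_1(D,B)\to\Tor_1(D,\Q)=V$ lies in the sum of the images of the groups
$H_1(\Pi_\chi;D)$. If $\Pi_\chi$ is trivial or cyclic, then $H_1(\Pi_\chi;D)=0$.
In all other cases its image lies in $H_1(Z;D)$. Since $B$ is a model, the image
of $\Tor_1(D,B)$ is $W$. Theorem 3 is proven.

\sect{5. Proofs of Theorems 1 and 2}

\pt{5.1. A dichotomy.} Let $M,\psi,K,\Lambda$ be as in Theorem 2. The fundamental
group of an incompressible torus contains an element $g\neq1$ of $\Ker\psi$, and
$1-g$ is invertible in $K$. So such a torus is $\Lambda$-acyclic. Therefore
$H_1(M;\Lambda)$ is the direct sum of the modules $H_1(N;\Lambda)$ over all
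pieces $N$.

Fix a hyperbolic piece $N$ and let $N^c$ be the closure of $M\setminus N$. In
Sect. 5.2--5.4 we prove the following statement.

\smallskip
$(*)$ {\sl Every submodule $W$ of
$H_1(M;\Lambda)=H_1(N;\Lambda)\oplus H_1(N^c;\Lambda)$ either contains the first
summand or is contained in the second.}

\pt{5.2.} Suppose that $\psi$ is dual to the fiber $S$ of a fibration
$M\to S^1$. By [Th2], we may choose the monodromy $f$ so that $N\cap S$ is a union
of essential subsurfaces $Y_1,\dots,Y_k$, permuted cyclically by $f$, with $f^k$
pseudo-Anosov on each of them. We have $K=\D(\pi_1(S))$. Shapiro's lemma
identifies $H_1(M;\Lambda)$ with $H_1(S;K)$ so that $t$ acts as the monodromy and
$H_1(N;\Lambda)=\oplus_iH_1(Y_i;K)$.

Apply Theorem 3 to $f^k$ and each $Y_i$. If $W$ contains one of the spaces
$H_1(Y_i;K)$, then it contains all of them, since it is $f$-invariant. Otherwise
$W$ projects to zero in each of them. This proves $(*)$ for fibered classes.

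\pt{5.3.} Suppose next that $M$ fibers over $S^1$ but $\psi$ is not a fibered
class. Choose an epimorphism $\eta:\pi\to\Z^2$ through which both $\psi$ and some
fibered class factor. We identify classes factoring through $\eta$ with
homomorphisms $\Z^2\to\Z$. The fibered classes form an open cone [Th1]. Hence
infinitely many primitive $\theta:\Z^2\to\Z$ are fibered.

Set $F=\D(\Ker\eta)$ and $R=F*\Z^2$. For $0\neq z\in\Z^2$, let $F[z]\subset R$ be
the crossed product of $F$ with $\langle z\rangle$. If $\theta$ is primitive and
$z$ generates $\Ker\theta$, then by (A) the ring $\Lambda_\theta$ associated with
$\theta$ is the Ore localization of $R$ at the non-zero elements of $F[z]$. So the
functor $X\mapsto X_\theta=\Lambda_\theta\otimes_RX$ is exact. Moreover,
$X_\theta=0$ if and only if $\dim_FF[z]x<\infty$ for all $x\in X$.

Observe that if $X_\theta=0$ for two non-proportional classes $\theta$, then
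$X_\theta=0$ for all primitive $\theta$. Indeed, let $y,z$ generate the two
kernels and let $x\in X$. The space $F[z]x$ has a finite $F$-basis $x_i$. So
$F[y]F[z]x=\sum_iF[y]x_i$ is finite dimensional. This space is invariant under
$\langle y,z\rangle$, which has finite index in $\Z^2$. Hence $\dim_FRx<\infty$.

Set $A=H_1(N;R)$ and $A^c=H_1(N^c;R)$. By exactness and Sect. 5.1,
$(A\oplus A^c)_\theta=H_1(M;\Lambda_\theta)$. Given a submodule $W$ of
$(A\oplus A^c)_\psi$, let $W^0$ be its preimage in $A\oplus A^c$. Then
$(W^0)_\psi=W$. Let $X^1$ be the projection of $W^0$ to $A$ and set
$X^2=A/(A\cap W^0)$. The submodule $(W^0)_\theta$ satisfies the dichotomy $(*)$
exactly when $(X^1)_\theta=0$ or $(X^2)_\theta=0$. By Sect. 5.2, this happens for
infinitely many $\theta$. So one of $X^1,X^2$ vanishes after two non-proportional
localizations, and therefore after localization at $\psi$. This proves $(*)$ for
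$W$.

\pt{5.4.} In general, since $M$ has a hyperbolic piece, it has a finite regular
covering $\hat M$ which fibers over $S^1$, see [Ag1], [Ag2], [Wi], [PW]. Let
$\hat\psi$ be the primitive class of which the pull-back of $\psi$ is a positive
multiple. Let $\hat K\subset\hat\Lambda$ be the associated rings. By (A),
$\Lambda=\oplus_h\hat\Lambda h$, where $h$ runs over coset representatives of
$\pi_1(\hat M)$ in $\pi$. Thus, as $\hat\Lambda$-modules,
$$H_1(M;\Lambda)=H_1(\hat M;\hat\Lambda),\qquad
H_1(N;\Lambda)=\oplus_jH_1(\hat N_j;\hat\Lambda).\eqno(5.1)$$
Here the $\hat N_j$ are the components of the preimage of $N$; they are hyperbolic
pieces of $\hat M$. Multiplication by elements of $\pi$ permutes the summands
$H_1(\hat N_j;\hat\Lambda)$ transitively. By Sect. 5.2 and 5.3, a
$\Lambda$-submodule $W$ either contains one of these summands, and then all of
them, or projects to zero in each of them. This completes the proof of $(*)$.

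\pt{5.5. The hyperbolic pieces.} If $\psi|_N=0$, then $H_1(N;\Lambda)$ is obtained
by extension of scalars from $H_1(N;\D(\pi_1(N)))$. The latter vanishes because $N$
is $L^2$-acyclic [Lu, Theorem 4.1].

Let $\psi|_N=n\chi$ with $n\geq1$ and $\chi$ primitive. Let $K_N\subset\Lambda_N$
be the rings associated with $(N,\chi)$. For a $\Lambda_N$-module $X$ we have
$$\Lambda\otimes_{\Lambda_N}X=\bigoplus_{i=0}^{n-1}t^iK\otimes_{K_N}X.$$
So this functor is exact and multiplies ranks by $n$. By (0.1),
$$\rk_KH_1(N;\Lambda)=n\|\chi\|_T=\|\psi|_N\|_T.$$
This number is positive since $N$ is hyperbolic [Th1]. Now $(*)$ shows that
$H_1(N;\Lambda)$ is simple. Taking $N=M$, we obtain Theorem 1.

Suppose that the simple modules of two different hyperbolic pieces were
isomorphic. Then the graph of an isomorphism would be a submodule violating $(*)$.
Hence they are pairwise non-isomorphic.

We show that $H_1(N;\Lambda)$ is not cyclotomic. Let $g\in\pi$ with
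$\psi(g)=m\neq0$. The group $\pi$ is residually finite [He]. So it has a finite
quotient, of order $e$ say, in which $\pi_1(N)\cap\Ker\psi$ has non-trivial image.
Let $\hat M$ be the regular covering corresponding to the intersection of the
kernel of this quotient with $\psi^{-1}(em\Z)$. We use the notation of Sect. 5.4
for this covering; formulas (5.1) remain valid. We have $g^e\in\pi_1(\hat M)$ and
$\hat\psi(g^e)=\pm1$. The module $\Lambda/\Lambda(1-g)$ is a quotient of
$$\Lambda/\Lambda(1-g^e)\cong\oplus_h\hat\Lambda/\hat\Lambda(1-hg^eh^{-1}).$$
Hence all its composition factors over $\hat\Lambda$ have $\hat K$-rank $1$.

On the other hand, each module $H_1(\hat N_j;\hat\Lambda)$ is simple, by what we
have already proven. Let $\hat\chi$ be the primitive class on $\hat N_j$ of which
the pull-back of $\chi$ is a positive multiple. Let $d\geq2$ be the index of
$\Ker\hat\chi$ in $\Ker\chi$. The multiplicativity of the Thurston norm in finite
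coverings [Ga] gives $\|\hat\chi\|_T=d\,\|\chi\|_T\geq2$. The restriction of
$\hat\psi$ to $\hat N_j$ is a non-zero integer multiple of $\hat\chi$. So
$H_1(\hat N_j;\hat\Lambda)$ has rank at least $2$. By (5.1), $H_1(N;\Lambda)$
cannot be a composition factor of $\Lambda/\Lambda(1-g)$.

\pt{5.6. The Seifert pieces.} Let $N$ be a Seifert piece. Triangulate its base so
that the singular points are vertices, and filter $N$ by the preimages of the
skeleta. The first page of the resulting spectral sequence is a finite sum of
homology modules of fibers. A fiber represents an element $g\neq1$ of $\pi$. Its
homology is $\Lambda/\Lambda(1-g)$, concentrated in degree $0$, and this module
vanishes if $\psi(g)=0$. Therefore all composition factors of $H_1(N;\Lambda)$ are
cyclotomic. Taking for $C$ the sum of these modules over all Seifert pieces, we
complete the proof of Theorem 2.

\sect{6. Special cases}

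\pt{6.1. Knots.} Let $M$ be the exterior of a non-trivial knot of genus $g$ in
$S^3$ and let $\psi$ generate $H^1(M;\Z)$. If the knot is hyperbolic, then its
noncommutative Alexander polynomial is irreducible of degree $2g-1$. This holds
even when the classical polynomial is reducible or equal to $1$.

Consider next a satellite with hyperbolic pattern, winding number $w\neq0$, and
hyperbolic companion of genus $h$. Seifert's formula [Se] writes the classical
polynomial as a product of two terms, each of which may factor further. By
Theorem 2, the noncommutative polynomial has exactly two irreducible factors. Their
degrees are $|w|(2h-1)$ and $2g-1-|w|(2h-1)$.

More generally, suppose that all pieces of an admissible manifold are hyperbolic.
Then the submodules of $H_1(M;\Lambda)$ correspond bijectively to the sets of
pieces on which $\psi$ is non-zero.

\pt{6.2. The norm from a single cycle.} Let $M$ be hyperbolic and set
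$n=\|\psi\|_T$. By Theorem 1, any non-zero $x\in H_1(M;\Lambda)$ generates this
module. Hence $x,tx,\dots,t^{n-1}x$ is a $K$-basis. Thus the Thurston norm is the
order of the shortest linear recurrence over $K$ satisfied by the translates of any
one non-zero homology class.

\pt{6.3. Pseudo-Anosov maps.} Let $f$ be an orientation-preserving homeomorphism
of a compact connected oriented surface $S$ with $\chi(S)<0$. We claim that the
following conditions are equivalent.

\smallskip
(a) The map $f$ is isotopic to a pseudo-Anosov map.

(b) No lift of a positive power of $f$ to a finite connected covering $\hat S$ of
$S$ preserves a non-zero proper subspace of $H_1(\hat S;\D(\pi_1(\hat S)))$.

\smallskip
Lifts and powers of pseudo-Anosov maps are pseudo-Anosov, so (a) implies (b) by
Theorem 3. If $f$ is periodic, then some power has a lift acting trivially, and we
may take $\hat S$ with $\chi(\hat S)\leq-2$. The homology has dimension
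$-\chi(\hat S)$, so (b) fails. If $f$ is reducible, then a power of $f$ fixes an
essential non-peripheral curve up to isotopy. In a covering of degree at most $2$,
the preimage of this curve cuts the surface into two parts of negative Euler
characteristic. A lift of a further power preserves both parts. Their homology
spaces are non-zero invariant direct summands, so (b) fails again.

\pt{6.4. Remark.} The proof uses, in Sect. 4.1, that the whole group ring of the
fiber embeds in the coefficient skew field. It therefore says nothing about the
modules of Cochran and Harvey associated with solvable quotients of $\pi$. We do
not know whether these modules are simple for a fibered hyperbolic manifold and all
sufficiently deep solvable quotients.

\sect{Bibliography}
\skipaline
{\parindent=0pt \parskip=3pt

[Ag1] I. Agol, {\it Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

[Ag2] I. Agol, {\it The virtual Haken conjecture}, with an appendix by I. Agol,
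D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

[BFH] M. Bestvina, M. Feighn, M. Handel, {\it Laminations, trees, and irreducible
automorphisms of free groups}, Geom. Funct. Anal. 7 (1997), 215--244.

[BG] R. Bieri, R. Geoghegan, {\it Limit sets for modules over groups on CAT(0)
spaces: from the Euclidean to the hyperbolic}, Proc. London Math. Soc. 112 (2016).

[CB] A. Casson, S. Bleiler, Automorphisms of surfaces after Nielsen and Thurston.
Cambridge Univ. Press, 1988.

[Co] T. Cochran, {\it Noncommutative knot theory}, Algebr. Geom. Topol. 4 (2004),
347--398.

[Coh] P. M. Cohn, Free ideal rings and localization in general rings. Cambridge
Univ. Press, 2006.

[FLP] A. Fathi, F. Laudenbach, V. Po\'enaru, Travaux de Thurston sur les surfaces.
Ast\'erisque 66--67, 1979.

[FL1] S. Friedl, W. L\"uck, {\it $L^2$-Euler characteristics and the Thurston
norm}, Proc. London Math. Soc. 118 (2019), 857--900.

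[Fr2] S. Friedl, {\it Realizations of Seifert matrices by hyperbolic knots},
J. Knot Theory Ramifications 18 (2009).

[FV] S. Friedl, S. Vidussi, {\it The Thurston norm and twisted Alexander
polynomials}, J. Reine Angew. Math. 707 (2015), 87--102.

[Ga] D. Gabai, {\it Foliations and the topology of 3-manifolds}, J. Differential
Geom. 18 (1983), 445--503.

[Ha] S. Harvey, {\it Higher-order polynomial invariants of 3-manifolds giving lower
bounds for the Thurston norm}, Topology 44 (2005), 895--945.

[He] J. Hempel, {\it Residual finiteness for 3-manifolds}, in: Combinatorial group
theory and topology, Ann. of Math. Stud. 111, 1987, 379--396.

[HL] F. Henneke, D. L\'opez-\'Alvarez, {\it Pseudo-Sylvester domains and skew
Laurent polynomials over firs}, J. Algebra Appl. 21 (2022).

[Ja] A. Jaikin-Zapirain, {\it Free groups are $L^2$-subgroup rigid}, preprint, 2024.

[JKS] A. Jaikin-Zapirain, M. Kudlinska, P. S\'anchez-Peralta, {\it Thurston norm,
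polytopes and splitting complexity}, arXiv:2606.31774.

[JL] A. Jaikin-Zapirain, D. L\'opez-\'Alvarez, {\it The strong Atiyah and L\"uck
approximation conjectures for one-relator groups}, Math. Ann. 376 (2020),
1741--1793.

[Ki] D. Kielak, {\it Residually finite rationally solvable groups and virtual
fibring}, J. Amer. Math. Soc. 33 (2020), 451--486.

[KM] T. Koberda, \L. P. Michalak, {\it Cyclotomic polynomials and homological
criteria for mapping class types}, arXiv:2607.14599.

[Ko] T. Koberda, {\it Asymptotic linearity of the mapping class group and a
homological version of the Nielsen-Thurston classification}, arXiv:0902.2810.

[Li] P. Linnell, {\it Division rings and group von Neumann algebras}, Forum Math. 5
(1993), 561--576.

[Lu] W. L\"uck, $L^2$-invariants: theory and applications to geometry and
$K$-theory. Springer, 2002.

[McM] C. McMullen, {\it The Alexander polynomial of a 3-manifold and the Thurston
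norm on cohomology}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 153--171.

[MS] J. Malestein, J. Souto, {\it On genericity of pseudo-Anosovs in the Torelli
group}, arXiv:1102.0601.

[PW] P. Przytycki, D. Wise, {\it Mixed 3-manifolds are virtually special}, J. Amer.
Math. Soc. 31 (2018), 319--347.

[Se] H. Seifert, {\it On the homology invariants of knots}, Quart. J. Math. Oxford
(2) 1 (1950), 23--32.

[SP] P. S\'anchez-Peralta, {\it Simon's knot genus problem and Lewin 3-manifold
groups}, arXiv:2603.26580.

[SS] P. Scott, G. Swarup, {\it Geometric finiteness of certain Kleinian groups},
Proc. Amer. Math. Soc. 109 (1990), 765--768.

[Th1] W. Thurston, {\it A norm for the homology of 3-manifolds}, Mem. Amer. Math.
Soc. 59 (1986), no. 339, 99--130.

[Th2] W. Thurston, {\it Hyperbolic structures on 3-manifolds, II: Surface groups and
3-manifolds which fiber over the circle}, math.GT/9801045.

[Tu] V. Turaev, {\it A homological estimate for the Thurston norm}, arXiv preprint,
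July 2002.

[Wi] D. Wise, The structure of groups with a quasiconvex hierarchy. Ann. of Math.
Stud. 209, Princeton Univ. Press, 2021.

}
\end{document}
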